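# Directed Disjoint Paths is fixed-parameter tractable on tournaments (and relatives)

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Directed Disjoint Paths problem ($k$-DDP) asks for $k$ vertex-disjoint paths joining $k$ prescribed pairs of vertices of a digraph. On semicomplete digraphs, Chudnovsky, Scott, and Seymour [Adv. Math. 2015] solved it in polynomial time for each fixed $k$, and its fixed-parameter tractability has remained open, even on tournaments. Gomes, Lopes, and Sau [ICALP 2025] gave an FPT algorithm for the relaxation in which every vertex may lie on $c>k/2$ paths. We remove the condition on $c$. On semicomplete digraphs, $k$-DDP can be solved in time $2^{O(k\log k)}n^{O(1)}$, and so can its relaxation for every congestion $c$. Both problems are also FPT parameterized by $k+h$ when every vertex has at most $h$ non-neighbors. The proof is an irrelevant vertex argument in which directed pathwidth is replaced by a width measure based on modules. Finally, we reduce 3-SAT with $m$ clauses to $k$-DDP on tournaments with $k=O(m/\log m)$.

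## 1 Introduction

An instance of Directed Disjoint Paths ($k$-DDP) consists of an $n$-vertex digraph and $k$ *requests* $(s_1,t_1),\dots,(s_k,t_k)$. The task is to join each $s_i$ to $t_i$ by pairwise vertex-disjoint paths. The undirected problem is fixed-parameter tractable (FPT) in $k$ by a theorem of Robertson and Seymour [17]. The directed problem is NP-complete for $k=2$ [9], and it is W[1]-hard on acyclic digraphs [18].

More is possible on tournaments, and on *semicomplete* digraphs, in which every two vertices are adjacent. For this class, Bang-Jensen and Thomassen [2] solved the case $k=2$. Chudnovsky, Scott, and Seymour [6] gave an algorithm for all $k$, with running time a polynomial whose degree grows with $k$. When $k$ is part of the input, the problem is NP-complete on tournaments, as shown by Gomes, Lopes, and Sau [12].

Fomin and Pilipczuk [8] proved that the edge-disjoint variant is FPT on semicomplete digraphs. Their algorithm deletes *irrelevant* vertices, whose removal does not change the answer, until the directed pathwidth is bounded. They also showed that this plan fails for vertex-disjoint paths: there are instances with $k=2$ and arbitrarily large pathwidth in which every vertex is needed. They left open whether $k$-DDP is FPT on semicomplete digraphs.

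The closest result concerns $(k,c)$-DDP, where each vertex may lie on up to $c$ paths. On general digraphs this problem is NP-complete for all fixed $c$ and $k\ge 3c-1$ [3]. Gomes, Lopes, and Sau [12] proved that it is FPT on semicomplete digraphs when $c>k/2$, and that the pathwidth approach fails when $c\le k/2$. To our knowledge this is still the best result; see the recent account in [5].

Two larger classes have also been studied. A digraph is *$h$-semicomplete* if every vertex has at most $h$ non-neighbors [13]. The vertex set of such a digraph can be partitioned into $h+1$ semicomplete parts. On digraphs with a partition into $h$ semicomplete parts, $k$-DDP is polynomial for fixed $k$ and $h$ [7], but W[1]-hard parameterized by $k+h$ [12]. For $h$-semicomplete digraphs, fixed-parameter tractability is left open in [12], even when $c>k/2$.

**Our contributions.** We answer both questions.

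**Theorem 1.** *$k$-DDP can be solved deterministically in time $2^{O(k\log k)}n^{O(1)}$ on semicomplete digraphs, and in time $(k+h)^{O(k(h+1))}n^{O(1)}$ on $h$-semicomplete digraphs.*

The main algorithmic theorem of [12] then extends to the whole range of the congestion.

**Theorem 2.** *$(k,c)$-DDP, with $c\geq 1$ arbitrary and part of the input, can be solved in time $2^{O(k\log k)}n^{O(1)}$ on semicomplete digraphs. On $h$-semicomplete digraphs it is FPT parameterized by $k+h$.*

The NP-hardness proof of [12] uses a number of requests linear in the size of the formula. We save a logarithmic factor.

**Theorem 3.** *There is a polynomial-time reduction that maps a 3-CNF formula with $m$ clauses to an equivalent instance of $k$-DDP on a tournament, with $k=O(m/\log m)$.*

Hence an algorithm running in time $2^{o(k\log k)}n^{O(1)}$ on tournaments would solve 3-SAT in time $2^{o(m)}$. In the terminology of [14], this would make Theorem 1 tight for $h=0$ under the Exponential Time Hypothesis. Recent preprints [1, 15] treat that hypothesis as refuted. We therefore state Theorem 3 as a reduction and do not claim that our running time is optimal.

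**Organization.** Section 2 outlines the proofs and Section 3 contains preliminaries. Theorem 3 is proved in Section 4. Theorems 1 and 2 are proved in Section 5, which is independent of Section 4. Section 6 lists open problems.

## 2 Overview of our techniques

The counterexample of [8] consists of two paths $u_1\dots u_N$ and $v_N\dots v_1$ and the arcs $(u_i,v_i)$. All other arcs go backwards along a path or from the second path to the first. Its pathwidth is large. However, after deleting $u_i$ and $v_i$, the set $\{u_j,v_j: j>i\}$ is a module: every other vertex dominates all of it or is dominated by all of it. We call a configuration of this kind a *frame*. We show that every large vertex set $W$ is either split by a frame with a small separator or leads to an irrelevant vertex.

If no small directed separation splits $W$, we find a *hub*, a matching whose arcs are joined to one another by many paths of length two. Hubs are relatives of the triples of Fradkin and Seymour [10]. We find them with degree orderings, a tool used in [8].

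To reroute a solution through the hub, we must bring the sources to the hub and the hub to the targets. This looks like a two-commodity problem. The main idea is to classify the vertices by their adjacency to the hub, and to search along out-arcs from one class and along in-arcs from the other. In the resulting auxiliary digraph the two commodities become one, and small cuts are frames. Menger's theorem then gives either an irrelevant vertex, much as in the clique minor case of [17], or a frame that brings us closer to splitting $W$.

Repeated splitting, as in the treewidth approximation of [17], gives a decomposition of width $O(k+h)$. We finish by dynamic programming, pruning the tables by Gaussian elimination in the manner of Bodlaender, Cygan, Kratsch, and Nederlof [4].

For Theorem 3 we use the correspondence between routing and products of permutations, which goes back to [11]; see [19] for related hardness results. We store $\Theta(k\log k)$ bits in a permutation of $k$ points using butterfly networks, and we use a few extra points to enforce correlated choices.

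## 3 Definitions and preliminaries

### 3.1 Digraphs and paths

Digraphs have no loops or parallel arcs, but may contain both $(u,v)$ and $(v,u)$. Paths and walks are directed, and *disjoint* means vertex-disjoint. A *midpoint from $u$ to $v$* is a vertex $w$ such that $(u,w)$ and $(w,v)$ are arcs. We write $[k]=\{1,\dots,k\}$.

In $k$-DDP we assume that $k\ge2$ and that the $2k$ terminals are distinct; $T$ denotes their set. A vertex $v\notin T$ is *irrelevant* if $D-v$ has a solution whenever $D$ has one. A solution is *minimum* if it has the fewest vertices possible.

We use Menger's theorem in the following form. For vertex sets $A$ and $B$, the maximum number of disjoint paths from $A$ to $B$ equals the minimum size of a vertex set meeting all such paths. Both objects can be computed in polynomial time. By minimum-cost flow, so can a family with a prescribed number of such paths and the fewest vertices.

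### 3.2 Frames

Let $D$ be an $h$-semicomplete digraph with vertex set $V$.

**Definition 4.** A *frame* is a partition $(X^-,X^+,Z,M)$ of $V$, with empty parts allowed, such that there is no arc from $X^-$ to $M$ and no arc from $M$ to $X^+$. Its *interior* is $M$, its *exterior* is $X=X^-\cup X^+$, and its *order* is $|Z|$.

**Lemma 5.** *Let $(X^-,X^+,Z,M)$ and $(X_1^-,X_1^+,Z_1,M_1)$ be frames.*

*(a) The set $M\cap M_1$ is the interior of a frame of order $|Z\cup Z_1|$.*

*(b) If $|M\cap M_1|>h$, then $X_1^-\cap X^+=\emptyset$. If also $|M_1\cap X^-|>h$, then $X_1^-\subseteq X^-\cup Z$. The same holds with the signs exchanged.*

*Proof.* For (a), a vertex outside $(M\cap M_1)\cup Z\cup Z_1$ lies in $X^-\cup X_1^-$ or in $X^+\cup X_1^+$. So it sends no arc to $M\cap M_1$ or receives none from it.

For (b), a vertex of $X_1^-\cap X^+$ has no neighbor in $M\cap M_1$, and a vertex of $X_1^-\cap M$ has no neighbor in $M_1\cap X^-$. In either case it would have more than $h$ non-neighbors. ∎

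### 3.3 Midpoints in tournaments

**Lemma 6.** *Let $\rho\ge1$. In a tournament, call an ordered pair $(u,v)$ of distinct vertices* poor *if $\deg^+(u)\ge\deg^+(v)$ and there are fewer than $\rho$ midpoints from $u$ to $v$. Every vertex is the first entry of at most $4\rho$ poor pairs, and the second entry of at most $4\rho$.*

*Proof.* Let $p(u,v)$ be the number of midpoints from $u$ to $v$. Since $\deg^+(u)-\deg^+(v)=p(u,v)-p(v,u)\pm1$, a poor pair satisfies $p(v,u)\le\rho$.

Fix $u$. Let $A$ and $B$ be the sets of out-neighbors and in-neighbors $v$ of $u$, respectively, for which $(u,v)$ is poor. If $A\ne\emptyset$, some $v\in A$ has at least $(|A|-1)/2$ in-neighbors in $A$. They are midpoints from $u$ to $v$, so $|A|\le2\rho-1$. If $B\neq\emptyset$, some $v\in B$ has at least $(|B|-1)/2$ out-neighbors in $B$. They are midpoints from $v$ to $u$, so $|B|\le2\rho+1$. Reversing all arcs gives the second bound. ∎

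## 4 Hardness results

A *product instance* is a sequence $\Sigma_1,\dots,\Sigma_N$ of nonempty sets of permutations of a common set of *tracks*. It is *positive* if one permutation can be chosen from each set so that their product is the identity. Products are read from left to right.

### 4.1 From formulas to permutations

**Lemma 7.** *A 3-CNF formula with $m$ clauses can be transformed in polynomial time into an equivalent product instance with $O(m/\log m)$ tracks and $O(m)$ sets, each of size at most seven.*

*Proof.* Replace the occurrences of each variable by fresh variables tied together by a cycle of implications. This increases $m$ by a constant factor. We may thus assume that each variable occurs at most three times, and at most once per clause. Let $L=\lceil\frac12\log_2m\rceil$, where we assume $m\ge4$.

**Construction.** Assign values $\varphi(x)\in[L]$ to the variables as evenly as possible. The *type* of a clause is the list of the $\varphi$-values of its variables, so there are at most $(L+1)^3$ types. Assign values $\psi(C)\in[L]$ to the clauses, evenly within each type. For all $a,b\in[L]$, the number of occurrences $(x,C)$ with $\varphi(x)=a$ and $\psi(C)=b$ is then $O(m/L^2+L^3)=O(m/L^2)$. Let $g$ be the least integer such that $g2^{L-1}$ bounds all these numbers.

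For each integer $\delta$ with $|\delta|<L$, take $g$ copies of the cube $\{0,1\}^L$. The tracks are the vertices of these cubes, and there are $O(m/L+L2^L)=O(m/\log m)$ of them. To each occurrence $e=(x,C)$ assign its own cube edge, in direction $\varphi(x)$ and in a cube with $\delta=\psi(C)-\varphi(x)$. Let $\tau_e$ exchange the ends of this edge. The transpositions belonging to one variable are disjoint, and so are those belonging to one clause.

First list the variables by nondecreasing $\varphi$. The set for $x$ contains the identity, representing false, and the product of all $\tau_{(x,C)}$, representing true. Then list the clauses by nonincreasing $\psi$. For each satisfying assignment of the variables of $C$, the set for $C$ contains the product of the $\tau_{(x,C)}$ with $x$ true.

**Correctness.** Fix a choice from each set, and consider one cube. The variables apply $\pi_1\cdots\pi_L$ to it, and the clauses then apply $\pi'_L\cdots\pi'_1$. Here $\pi_a$ and $\pi'_a$ are products of disjoint transpositions in direction $a$. The result is the identity exactly when $\pi_1\cdots\pi_L=\pi'_1\cdots\pi'_L$.

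Only $\pi_1$ and $\pi_1'$ change the first coordinate, and they change nothing else. So this equality forces $\pi_1=\pi'_1$, and by cancellation $\pi_a=\pi'_a$ for all $a$. Thus the total product is the identity exactly when the variables and the clauses agree on every occurrence. Such a choice exists exactly when the formula is satisfiable. ∎

### 4.2 From permutations to tournaments

Call a product instance *simple* if each of its sets is a singleton or has the form $\{\mathrm{id},\lambda\}$ with $\lambda$ a single cycle.

**Lemma 8.** *A product instance with $N$ sets of size at most seven can be transformed in polynomial time into an equivalent simple instance with $O(\sqrt N)$ additional tracks.*

*Proof.* Divide the sequence into blocks of at most $\lceil\sqrt N\rceil$ consecutive sets, using $O(\sqrt N)$ blocks. Give each block two new tracks $z,z'$. Give each position within a block new tracks $u_a,v_a,w_a$ for $a\in[7]$. These are shared by all blocks, but differ between positions.

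Consider a set $\Sigma=\{\sigma_1,\dots,\sigma_d\}$, with the tracks of its block and position. Let $\gamma$ be the cycle $(z'\,u_1\dots u_d)$. Write $\sigma_a\gamma$ as a list of its nontrivial cycles, followed by the fixed points $(v_a)(z)(w_a)$. Let $\lambda_a$ be the single cycle obtained by concatenating this list. Let $\lambda'_a$ be the cycle formed by the first entries of the listed cycles, in reverse order. Then
$$\lambda_a\lambda'_a=\sigma_a\gamma,\qquad \lambda_a(z)=w_a,\qquad \lambda'_a(z)=v_a.$$
Replace $\Sigma$ by
$$\{\mathrm{id},\lambda_1\},\ \{\mathrm{id},\lambda'_1\},\ \dots,\ \{\mathrm{id},\lambda_d\},\ \{\mathrm{id},\lambda'_d\},\ \{\gamma^{-1}\}.$$
Choosing $\lambda_a$ and $\lambda_a'$ and no other optional cycle yields $\sigma_a$. So positive instances remain positive.

Conversely, consider a choice whose product is the identity. The tracks $z,z'$ of a block are moved by no other block, so the product over that block fixes them. Suppose that exactly one member of some pair $\lambda_a,\lambda'_a$ is chosen, and take the first such pair in the block. It sends $z$ to $v_a$ or $w_a$, and nothing later in the block moves these tracks. This is a contradiction, so every pair is chosen entirely or not at all.

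If $j$ pairs are chosen in the replacement of $\Sigma$, then it acts on the new tracks as $\gamma^{j-1}$. For $j\ne1$ this sends $z'$ to some $u_a$. The first such event in a block is again never undone. Hence $j=1$ throughout, and the choice corresponds to a solution of the original instance. ∎

*Proof of Theorem 3.* Lemmas 7 and 8 give a simple instance $\Sigma_1,\dots,\Sigma_N$ with $k=O(m/\log m)$ tracks. Take layers $V_0,\dots,V_N$, each a copy of the set of tracks. For $\sigma\in\Sigma_j$ and each track $i$, add an arc from $i\in V_{j-1}$ to $\sigma(i)\in V_j$. Orient all other pairs in different layers from the later layer to the earlier one, and pairs within a layer arbitrarily. For each track $i$, request a path from $i\in V_0$ to $i\in V_N$.

Each requested path meets every layer, and each layer has $k$ vertices. So in a solution every path meets every layer exactly once, in order. Solutions therefore correspond to choices of perfect matchings from $V_{j-1}$ to $V_j$, for $j\in[N]$, whose product is the identity. The arcs from $V_{j-1}$ to $V_j$ form isolated edges and at most one even cycle. Their perfect matchings are exactly the members of $\Sigma_j$. ∎

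## 5 Algorithmic results

Fix an instance of $k$-DDP on an $h$-semicomplete digraph $D$ with vertex set $V\neq T$, and put
$$q=22(k+h).$$
We make no attempt to optimize constants. In Sections 5.1–5.4, polynomial time means polynomial in $n$, with an exponent independent of $k$ and $h$.

**Definition 9.** A *description* of a set $Y\subseteq V$ is a partition of $V\setminus Y$ into a set $S$ of *listed* vertices and *classes* $C_1,\dots,C_p$, each of size at least $k+h$. It comes with a partition $(Y_j^-,Y_j^+)$ of $Y$ for each $j$, such that there is no arc from $Y_j^-$ to $C_j$ and no arc from $C_j$ to $Y_j^+$. Its *weight* is $|S|+(k+2h)p$.

A *decomposition of width at most $\omega$* is a rooted binary tree of nonempty vertex sets, with root $V\setminus T$ and singletons as leaves. Each inner node is the disjoint union of its two children and comes with a description of weight at most $\omega$.

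The size condition on classes is harmless: listing the vertices of a smaller class does not increase the weight. We do this without further mention. When $h=0$, all vertices of a class have the same in- and out-neighbors in $Y$.

**Theorem 10.** *In polynomial time one can find an irrelevant vertex or a decomposition of width at most $17000q$.*

**Theorem 11.** *Given a decomposition of width at most $17000q$, the instance can be solved in time $(k+h)^{O(k(h+1))}n^{O(1)}$.*

These two statements imply the main results.

*Proof of Theorem 1.* Apply Theorem 10 and delete irrelevant vertices for as long as they are found. The digraph remains $h$-semicomplete. After at most $n$ rounds, either only terminals remain, in which case the instance is trivial, or Theorem 11 applies. ∎

*Proof of Theorem 2.* We use the standard duplication of vertices, as in [12]. We may assume $c\le k$, and we reject if some vertex is an end of more than $c$ requests. Replace each vertex by a tournament on $c$ copies. Replace each arc $(u,v)$ by all arcs from copies of $u$ to copies of $v$. Give every request its own copies of its ends. If $s_i=t_i$, delete that request and its copy.

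A solution with congestion $c$ lifts to disjoint paths. Conversely, disjoint paths project to walks that contain a solution with congestion $c$. The new digraph is $ch$-semicomplete, so Theorem 1 applies. ∎

Theorem 10 is proved in Sections 5.1–5.4, and Theorem 11 in Section 5.5.

### 5.1 Finding a hub

**Definition 12.** For $W\subseteq V$, a frame $(X^-,X^+,Z,M)$ is *$W$-balanced* if both $|W\cap M|$ and $|W\cap X|$ are at least $|Z|+q$.

Let $U\subseteq V$, and let $(a_i,b_i)$, for $i\in[600q]$, be disjoint arcs of $D[U]$. Write $i\leadsto j$ if $U$ contains at least $60q$ midpoints from $b_i$ to $a_j$. These arcs form a *hub in $U$* if, for every $i$, each of the relations $i\leadsto j$ and $j\leadsto i$ fails for at most $250q$ indices $j$.

**Lemma 13.** *Let $W\subseteq V$, and let $(X_0^-,X_0^+,Z_0,U)$ be a frame of order at most $240q$ with $|W\cap U|\ge3500q$. In polynomial time one can find a $W$-balanced frame of order at most $840q$, or a hub in $U$ with the following property:*

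*$(\ast)$ If $(X^-,X^+,Z,M)$ is a frame and $M$ contains both ends of $t$ arcs of the hub, then $|W\cap M|\ge t-|Z|-2h-1$.*

*Proof.* Obtain a tournament $D^*$ from $D[U]$ by keeping one arc of each opposite pair and orienting non-adjacent pairs arbitrarily. Sort $U$ by nondecreasing out-degree in $D^*$. Cut this order into a prefix $U_1$ and a suffix $U_2$, each containing at least $1750q$ vertices of $W$.

Suppose that a set $S\subseteq U$ with $|S|<600q$ meets all paths of $D[U]$ from $W\cap U_1$ to $W\cap U_2$. Let $R$ be the set of vertices reachable from $(W\cap U_1)\setminus S$ in $D[U]-S$. Then
$$\bigl(X_0^-,\ X_0^+\cup(U\setminus(R\cup S)),\ Z_0\cup S,\ R\bigr)$$
is a frame of order at most $840q$. Its interior and exterior each contain at least $1150q$ vertices of $W$, so it is $W$-balanced.

Otherwise, take $600q$ disjoint paths $P_i$ in $D[U]$ from $W\cap U_1$ to $W\cap U_2$, with the fewest vertices in total. On each $P_i$ choose an arc $(a_i,b_i)$ from $U_1$ to $U_2$. In $D^*$, every $b_i$ has out-degree at least that of every $a_j$. All but at most $2h$ of the midpoints from $b_i$ to $a_j$ in $D^*$ are midpoints in $D$. Lemma 6 with $\rho=60q+2h$ now shows that these arcs form a hub, since $4\rho\le250q$.

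To prove $(\ast)$, consider the $t$ indices $i$ with $a_i,b_i\in M$. At most $|W\cap M|$ of their paths start in $M$. For each remaining index, let $y_i$ be the last vertex of $P_i$ before $a_i$ that is outside $M$. It sends an arc to $M$, so $y_i\in Z\cup X^+$. At most $|Z|$ of the vertices $y_i$ lie in $Z$. It remains to show that the set $I$ of indices with $y_i\in X^+$ has size at most $2h+1$.

For $i,j\in I$, either $(y_i,b_j)$ is an arc or these vertices are non-adjacent. If $|I|\ge2h+2$, then $\binom{|I|}{2}>h|I|$. So there are distinct $i,j\in I$ for which both $(y_i,b_j)$ and $(y_j,b_i)$ are arcs. Exchanging the final parts of $P_i$ and $P_j$ along these arcs omits $a_i$ and $a_j$, contradicting the choice of the paths. ∎

### 5.2 Finding an irrelevant vertex

The next lemma is the core of the proof.

**Lemma 14.** *Given a hub in a set $U$, in polynomial time one can find an irrelevant vertex, or a set $K\subseteq U$ and a frame $(X^-,X^+,Z,M)$ such that*

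1. *$K\cap M=\emptyset$ and $|Z|+2h<|K|\le120q$, and*
2. *$M$ contains both ends of at least $450q$ arcs of the hub.*

*Proof.* Call the $1200q$ ends of the hub arcs *ports*. A vertex is *out-rich* if at least $7q$ ports are its out-neighbors, and *in-rich* if at least $7q$ ports are its in-neighbors. Each vertex is adjacent to at least $1200q-h-1$ ports, so it has at least one of these properties. Partition $V$ into the set $V^-$ of vertices that are not out-rich, the set $V^+$ of vertices that are not in-rich, and the set $V^0$ of vertices that are both out-rich and in-rich.

**The auxiliary digraph.** Define a digraph $H$ on $V$ as follows:

- a vertex of $V^-$ has arcs to its out-neighbors in $D$;
- a vertex of $V^+$ has arcs to its *in-neighbors* in $D$;
- a vertex of $V^0$ has no outgoing arcs.

In particular, a path of $H$ can meet $V^0$ only in its last vertex.

Given $A\subseteq V$, let $Z$ be a minimum set meeting all paths of $H$ from $A$ to $V^0$. Let $X$ be the set of vertices reachable from $A\setminus Z$ in $H-Z$, and let $M=V\setminus(X\cup Z)$. Then $A\cap M=\emptyset$, $X\cap V^0=\emptyset$, and $H$ has no arc from $X$ to $M$. By the definition of $H$, the partition $(X\cap V^-,X\cap V^+,Z,M)$ is a frame of $D$. We call it the *frame of $A$*.

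**The set $K$.** Call an index $i$ *good* if $a_i,b_i\in V^0$, and *bad* otherwise. If $x>0$ ports lie in $V^-$, they span at least $x(x-1-h)/2$ arcs and fewer than $7qx$ arcs. Hence $x\le14q+h$. The same bound holds for $V^+$, so at most $30q$ indices are bad.

For each bad $i$, choose good indices $i',i''$ with $i'\leadsto i\leadsto i''$. Choose in $U$ a midpoint $w_i$ from $b_{i'}$ to $a_i$ and a midpoint $w'_i$ from $b_i$ to $a_{i''}$. We make at most $60q$ choices of each kind. There are at least $320q$ candidates for each index and at least $60q$ for each midpoint. So we can greedily make all chosen indices distinct and all chosen midpoints distinct.

Define the walk $\Gamma_i=(a_i,b_i)$ for good $i$, and
$$\Gamma_i=(a_{i'},\,b_{i'},\,w_i,\,a_i,\,b_i,\,w'_i,\,a_{i''},\,b_{i''})$$
for bad $i$. Each $\Gamma_i$ begins and ends with a hub arc of good index. Each vertex lies on at most three of these walks. Put
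$$K=\{w_i,a_i,b_i,w'_i: i\text{ is bad}\}.$$
Then $K\subseteq U$ and $|K|\le120q$, and every $\Gamma_i$ is contained in $K\cup V^0$.

Let $\mathcal Q$ be a maximum family of disjoint paths of $H$ from $K$ to $V^0$. If $|\mathcal Q|<|K|-2h$, return $K$ and the frame of $K$. This frame has order $|\mathcal Q|$, which gives item 1. At least $570q$ hub arcs lie in $V^0\subseteq M\cup Z$, and at most $120q$ of them meet $Z$, which gives item 2.

From now on assume that the set $K_1$ of first vertices of the paths of $\mathcal Q$ satisfies $|K\setminus K_1|\le2h$. We will find an irrelevant vertex.

**Paths from the terminals.** Let $\mathcal R$ be a maximum family of disjoint paths of $H$ from $T$ to $V^0$. It has at most $2k$ paths. We modify it in two stages, keeping the number of paths. The first stage is the usual rerouting step associated with Pym's linkage theorem [16].

In the first stage, suppose that some $Q\in\mathcal Q$ meets $\mathcal R$ but its last vertex is not on $\mathcal R$. Let $v$ be the last vertex of $Q$ on $\mathcal R$. Since $v\notin V^0$, the path of $\mathcal R$ through $v$ leaves $v$ by an arc outside $\mathcal Q$. Replace its part after $v$ by the part of $Q$ after $v$. This decreases the number of arcs of $\mathcal R$ outside $\mathcal Q$, so the stage terminates. At its end, every path of $\mathcal Q$ that meets $\mathcal R$ has its last vertex on $\mathcal R$. There are at most $2k$ such paths, so $\mathcal R$ contains at most $2k$ vertices of $K_1$.

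In the second stage, suppose that a vertex $w$ on a path of $\mathcal R$, other than its last two vertices, has an arc in $H$ to some $v\in V^0\setminus V(\mathcal R)$. Replace the part of the path after $w$ by $v$. This shortens the path and adds only a vertex of $V^0$. When this stage terminates, the following hold.

- **(R1)** $\mathcal R$ contains at most $2k$ vertices of $K_1\setminus V^0$.
- **(R2)** Only the last two vertices of a path of $\mathcal R$ can have an arc in $H$ to $V^0\setminus V(\mathcal R)$.

Let $(X^-,X^+,Z,M)$ now be the frame of $T$. Since $|Z|=|\mathcal R|$, every path of $\mathcal R$ contains exactly one vertex of $Z$, and $Z\subseteq V(\mathcal R)$. Every path of $H$ from $X$ to $V^0$ meets $Z$. This has two consequences: each path of $\mathcal R$ stays in $M$ after its vertex of $Z$, and $|K_1\cap X|\le2k$.

Call a vertex *free* if it lies neither in $X$ nor on $\mathcal R$. Free vertices belong to $M$. Let $F_0$ consist of the last two vertices of each path of $\mathcal R$ (one vertex, for a trivial path), together with the non-free vertices of $K\setminus V^0$. By (R1) and the bounds above,
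$$|F_0|\le4k+(2h+2k+2k)=8k+2h.$$

**Claim 15.** *A vertex $w\notin F_0$ is free if it lies in $K\cup V^0$, or if it is a midpoint in $D$ between two vertices of $V^0\setminus F_0$.*

*Proof of the claim.* For $w\in K\setminus V^0$, this is the definition of $F_0$. A vertex of $V^0$ is not in $X$, and it can lie on $\mathcal R$ only as a last vertex, so the claim also holds for $w\in V^0$.

Let $w\notin V^0$ be a midpoint as in the statement. Whether $w\in V^-$ or $w\in V^+$, it has an arc in $H$ to a vertex of $V^0\setminus F_0$, and that vertex is free. Hence $w\notin X$, and $w\notin V(\mathcal R)$ by (R2). ◁

**Claim 16.** *Let $F\supseteq F_0$ with $|F|\le q$. If $x$ is out-rich and $y$ is in-rich, then $D$ has a walk from $x$ to $y$ with at most $14$ inner vertices, all free and outside $F$.*

*Proof of the claim.* The set $F$ meets at most $3q$ of the walks $\Gamma_i$, whereas $x$ has out-neighbors in at least $7q/2$ hub arcs. So there is an index $i$ such that $\Gamma_i$ avoids $F$ and $x$ has an arc to $a_i$ or $b_i$. Likewise, there is an index $j$ such that $\Gamma_j$ avoids $F$ and $a_j$ or $b_j$ has an arc to $y$. Let $\Gamma_i$ end at $b_{i^*}$, and let $\Gamma_j$ start at $a_{j^*}$. Both $i^*$ and $j^*$ are good.

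Since $30q+q+2\cdot250q<600q$, there is a good index $l$ with $a_l,b_l\notin F$ and $i^*\leadsto l\leadsto j^*$. Choose midpoints $w,w'\notin F$ from $b_{i^*}$ to $a_l$ and from $b_l$ to $a_{j^*}$, respectively.

Go from $x$ to $a_i$ or $b_i$ and follow $\Gamma_i$ to its end. Continue through $w,a_l,b_l,w'$, follow $\Gamma_j$ to $a_j$ or $b_j$, and finish at $y$. This walk has at most $5+4+5$ inner vertices. They avoid $F$ and are free by Claim 15. ◁

**Rerouting a solution.** Return any vertex $v^*\in V^0\setminus F_0$. One exists because $|V^0|\ge1140q$. It is free, so it lies in $M$ and is not a terminal. We show that it is irrelevant.

Let $P_1,\dots,P_k$ be a solution. Keep every path that avoids $M$. If $P_i$ meets $M$, let $x_i$ be the vertex preceding its first vertex in $M$, and let $y_i$ be the vertex following its last vertex in $M$. These exist because $T\cap M=\emptyset$, and all the vertices $x_i,y_i$ are distinct. Keep the parts of $P_i$ from $s_i$ to $x_i$ and from $y_i$ to $t_i$. Everything kept lies outside $M$.

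If $x_i$ is out-rich, put $x'_i=x_i$. Otherwise $x_i\in V^-$, so its arc into $M$ is an arc of $H$, and therefore $x_i\in Z$. Follow the path of $\mathcal R$ from $x_i$ until it first reaches a vertex $x'_i\notin V^-$. This is a path of $D$, and $x_i'$ is out-rich.

Symmetrically, if $y_i$ is in-rich, put $y'_i=y_i$. Otherwise $y_i\in V^+$ has an arc in $H$ to $M$, so $y_i\in Z$. Follow the path of $\mathcal R$ from $y_i$ until it first reaches a vertex $y'_i\notin V^+$. Read backwards, this is a path of $D$ from the in-rich vertex $y'_i$ to $y_i$.

These extensions start at distinct vertices of $Z$, so they lie on distinct paths of $\mathcal R$. The vertices they add belong to $M\cap V(\mathcal R)$.

Finally, join the pairs $x'_i,y'_i$ one at a time using Claim 16. Take $F$ to consist of $F_0$, the vertex $v^*$, and the inner vertices of the previous joining walks. This is allowed because
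$$|F|\le8k+2h+1+14(k-1)\le q.$$
The inner vertices of the joining walks lie in $M\setminus V(\mathcal R)$, so they avoid the kept parts and the extensions. We obtain pairwise disjoint walks from $s_i$ to $t_i$, for $i\in[k]$, that avoid $v^*$. They contain a solution in $D-v^*$. ∎

### 5.3 Finding a balanced frame

**Lemma 17.** *Given $W\subseteq V$ with $|W|\ge4000q$, in polynomial time one can find an irrelevant vertex or a $W$-balanced frame of order at most $840q$.*

*Proof.* We maintain two frames $(X_j^-,X_j^+,Z_j,M_j)$, for $j\in\{1,2\}$, each of order at most $120q$ and with $|W\setminus M_j|\le241q$. Initially both are $(\emptyset,\emptyset,\emptyset,V)$. Each round either finishes or increases $|X_1^-|+|X_2^+|$, so there are $O(n)$ rounds.

By Lemma 5(a), the set $U=M_1\cap M_2$ is the interior of a frame of order at most $240q$. Moreover, $|W\cap U|\ge3500q$. Apply Lemma 13, and then apply Lemma 14 to the resulting hub. Unless we are done, we obtain a set $K\subseteq U$ and a frame $(X^-,X^+,Z,M)$ of order at most $120q$. Property $(\ast)$ gives
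$$|W\cap M|\ge450q-120q-2h-1\ge|Z|+q.$$
If also $|W\cap X|\ge|Z|+q$, this frame is $W$-balanced and we return it. Otherwise $|W\setminus M|\le2|Z|+q\le241q$, so it may replace either of the two maintained frames.

Any two of $M,M_1,M_2$ share more than $h$ vertices of $W$. By Lemma 5(b) and $K\subseteq U$, the sets $X_1^-$, $X_2^+$, and $K$ are pairwise disjoint. Item 1 of Lemma 14 now yields
$$|K\cap X^-|+|K\cap X^+|=|K|-|K\cap Z|>|Z\cap X_1^-|+|Z\cap X_2^+|+2h.$$
Thus $|K\cap X^-|>|Z\cap X_1^-|+h$ or $|K\cap X^+|>|Z\cap X_2^+|+h$.

In the first case $|M_1\cap X^-|>h$, so Lemma 5(b) gives $X_1^-\subseteq X^-\cup Z$. Therefore
$$|X^-|\ge|X_1^-|-|Z\cap X_1^-|+|K\cap X^-|>|X_1^-|,$$
and we replace the first frame by the new one. In the second case, the symmetric argument gives $|X^+|>|X_2^+|$, and we replace the second frame. ∎

### 5.4 Building the decomposition

*Proof of Theorem 10.* We recursively decompose sets $Y$ that have a description of weight $\omega\le8000q$. We start with $Y=V\setminus T$, with all terminals listed and no classes. Singletons are leaves, so assume $|Y|\ge2$.

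If $\omega<8000q$, pick $y\in Y$ and give $Y$ the children $\{y\}$ and $Y\setminus\{y\}$. Listing $y$ gives a description of $Y\setminus\{y\}$ of weight $\omega+1$. We call this *peeling* $y$.

Suppose that $\omega=8000q$. Let $W$ consist of $S$ and $k+h$ vertices from each class. Then $|W|\ge\omega/2=4000q$, and we apply Lemma 17. If it finds an irrelevant vertex, we stop. Otherwise let $(X^-,X^+,Z,M)$ be the $W$-balanced frame it returns.

**The inner part.** Let $J$ be the set of indices $j$ for which $C_j$ meets $W\cap X$, and choose $x_j\in C_j\cap X$ for each $j\in J$. Obtain $Y'$ from $Y\cap M$ by removing the non-neighbors of all the $x_j$. At most $h|J|$ vertices are removed.

If $x_j\in X^-$, then no vertex of $Y_j^-\cap M$ is adjacent to $x_j$. Hence $Y'\subseteq Y_j^+$, and $C_j$ sends no arc to $Y'$. Symmetrically, if $x_j\in X^+$, then $C_j$ receives no arc from $Y'$. We can therefore describe $Y'$ with the following classes:

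- $X^-$ together with all $C_j\cap M$ such that $j\in J$ and $x_j\in X^-$;
- $X^+$ together with all $C_j\cap M$ such that $j\in J$ and $x_j\in X^+$;
- each $C_j\cap M$ with $j\notin J$.

The listed vertices are those of $(S\cap M)\cup Z$ and the removed vertices. Since $|W\cap X|\le|S\cap X|+(k+h)|J|$, the weight is at most
$$\omega-|S\cap X|+|Z|+h|J|+(k+2h)(2-|J|)\le\omega-|W\cap X|+|Z|+2(k+2h)<\omega.$$
The last inequality uses $|W\cap X|\ge|Z|+q$.

**The outer part.** Let $J'$ be the set of indices $j$ for which $C_j$ meets $W\cap M$, and choose $z_j\in C_j\cap M$ for each $j\in J'$. Obtain $Y''$ from $Y\cap X$ by removing the non-neighbors of all the $z_j$.

No vertex of $X^-\cap Y_j^+$ or $X^+\cap Y_j^-$ is adjacent to $z_j$. Hence $Y''\cap X^-\subseteq Y_j^-$ and $Y''\cap X^+\subseteq Y_j^+$ for $j\in J'$. So $M$, together with all $C_j\cap X$ for $j\in J'$, forms a single class for $Y''$, with the partition $(Y''\cap X^-,Y''\cap X^+)$. The other classes are the sets $C_j\cap X$ with $j\notin J'$. List $(S\cap X)\cup Z$ and the removed vertices. The same calculation bounds the weight by
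$$\omega-|W\cap M|+|Z|+(k+2h)<\omega.$$

**Assembling the tree.** The set $Y\setminus(Y'\cup Y'')$ has at most $|Z|+2hp\le8840q$ vertices. Peel them one at a time. The intermediate sets have descriptions of weight at most $17000q$. Then split $Y'\cup Y''$ into $Y'$ and $Y''$, omitting empty sets, and recurse on both.

If $Y'$ or $Y''$ equals $Y$, we have only found a lighter description of $Y$, and the next step peels a vertex. The final tree has fewer than $2n$ nodes, so Lemma 17 is called $O(n)$ times. ∎

### 5.5 Dynamic programming

Fix a decomposition of width at most $\omega=17000q$. Each of its descriptions has at most $\omega/(k+2h)\le p_0$ classes, where $p_0=374000$. Put
$$\ell=\omega+k(h+1)p_0=O(k(h+1)),\qquad d=\omega+(h+1)p_0=O(k+h).$$

A *linkage in $Y$* is a possibly empty sequence of disjoint paths of $D[Y]$. Its *size* is its number of vertices. The *trace* of a solution on a node $Y$ consists of its maximal subpaths inside $Y$. As $Y\cap T=\emptyset$, each such subpath has a predecessor and a successor in the solution, both outside $Y$.

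**Lemma 18.** *The trace of a minimum solution on an inner node $Y$ has at most $\ell$ paths.*

*Proof.* At most $|S|$ paths of the trace have a listed predecessor. Suppose that one solution path contains $h+2$ paths of the trace whose predecessors lie in the same class $C_j$. Let $v$ be the first of these predecessors. The first vertices of the $h+1$ later subpaths lie in $Y_j^-$, so they send no arc to $v$. They receive no arc from $v$ either, since such an arc would shorten the solution. Thus $v$ has $h+1$ non-neighbors, a contradiction. The trace therefore has at most $|S|+k(h+1)p\le\ell$ paths. ∎

A linkage $(Q_1,\dots,Q_r)$ in $Y$ *fits* a sequence $(u_1,v_1),\dots,(u_r,v_r)$ of pairs of vertices outside $Y$ if, for every $i$, there are arcs from $u_i$ to the first vertex of $Q_i$ and from the last vertex of $Q_i$ to $v_i$.

**Lemma 19.** *Let $Y$ be an inner node, and let $\mathcal F$ be a family of linkages in $Y$ with at most $\ell$ paths each. In time $(|\mathcal F|\,d^\ell n)^{O(1)}$ one can compute a subfamily $\mathcal F'$ with at most $(\ell+1)d^{2\ell}$ members and the following property. Whenever a member of $\mathcal F$ fits a sequence of pairs, so does a member of $\mathcal F'$ of no larger size.*

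*Proof.* Identify the vertices with distinct elements of a prime field $\mathbb F$ with $n<|\mathbb F|\le2n$. For $u\notin Y$ we define a function $f_u\colon Y\to\mathbb F$ that is nonzero exactly on the out-neighbors of $u$. For $u\in S$, take the indicator function. For $u\in C_j$, let $f_u$ be zero on $Y_j^+$ and equal to $\prod_z(y-z)$ at $y\in Y_j^-$, where $z$ ranges over the non-neighbors of $u$.

These polynomials have degree at most $h$. So all the $f_u$ lie in the span of $|S|+(h+1)p\le d$ explicit functions. Let $\alpha(y)\in\mathbb F^d$ list the values of these functions at $y$, padded with zeros. Symmetrically, define functions $g_v$ that are nonzero exactly on the in-neighbors of $v$, and vectors $\beta(y)\in\mathbb F^d$.

Treat each number $r\le\ell$ of paths separately. To a linkage whose $i$th path runs from $y_i$ to $y'_i$, assign the vector
$$\bigotimes_{i=1}^r\bigl(\alpha(y_i)\otimes\beta(y'_i)\bigr)\in\mathbb F^{d^{2r}}.$$
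The linkage fits $(u_1,v_1),\dots,(u_r,v_r)$ exactly when $\prod_i f_{u_i}(y_i)\,g_{v_i}(y'_i)\ne0$. For a fixed sequence of pairs, this product is a linear functional of the assigned vector.

Scan the linkages by nondecreasing size, and keep one if its vector is outside the span of those already kept. At most $d^{2r}$ are kept. The vector of a discarded linkage is a combination of vectors of kept linkages of no larger size. If a linear functional is nonzero on it, then it is nonzero on one of those vectors. ∎

*Proof of Theorem 11.* For each node $Y$ we compute a family $\mathcal F(Y)$ of linkages in $Y$ with the following property, where solutions are viewed as subdigraphs.

> For every minimum solution $\mathcal P$, there is a minimum solution $\mathcal P'$ such that $\mathcal P'-Y=\mathcal P-Y$ and the trace of $\mathcal P'$ on $Y$, in some order, belongs to $\mathcal F(Y)$.

At a leaf $\{y\}$, take the empty linkage and the linkage consisting of the one-vertex path $y$.

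At a node $Y$ with children $Y_1,Y_2$, consider every pair of members of $\mathcal F(Y_1)$ and $\mathcal F(Y_2)$. Arrange their paths in every order, and concatenate consecutive paths along arcs of $D$ in every possible way. Retain the resulting linkages with at most $\ell$ paths, and let $\mathcal F(Y)$ be the subfamily given by Lemma 19.

To verify the property, start with a minimum solution. Apply the property for $Y_1$ and then for $Y_2$. The second replacement preserves the trace on $Y_1$. By Lemma 18, the trace of the resulting solution on $Y$ is among the retained linkages. It fits its own sequence of predecessors and successors, so some member of $\mathcal F(Y)$ of no larger size fits that sequence too. Substituting this member gives the required minimum solution.

At the root, the trace of a solution consists of the interiors of those paths that are not single arcs. For each member of $\mathcal F(V\setminus T)$ with at most $k$ paths, try all injective assignments of its paths to requests. Accept if the paths fit their requests and every other request $(s_i,t_i)$ is an arc. Acceptance exhibits a solution, and the property above ensures acceptance whenever a solution exists.

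Each node generates at most $\bigl((\ell+1)d^{2\ell}\bigr)^2(2\ell)!\,4^\ell$ linkages. The total time is therefore
$$(\ell+d)^{O(\ell)}n^{O(1)}=(k+h)^{O(k(h+1))}n^{O(1)}.$$
∎

## 6 Future research

Theorems 1 and 2 establish fixed-parameter tractability on semicomplete and $h$-semicomplete digraphs for every congestion. Among the classes compared in [12], the next larger one consists of the digraphs partitioned into $h$ semicomplete parts, where the problem is W[1]-hard parameterized by $k+h$.

Several questions remain. The first is whether the dependence on $k$ can be reduced to $2^{o(k\log k)}$ on tournaments. By Theorem 3, such an algorithm would contain a subexponential algorithm for 3-SAT. The second is whether the product $kh$ in the exponent of Theorem 1 is needed. In our proof it arises only from Lemma 18.

Two earlier questions are not settled by our results. Gomes, Lopes, and Sau [12] ask whether $(k,c)$-DDP is NP-hard on tournaments when $c>k/2$ and $k$ is part of the input. Chudnovsky, Scott, and Seymour [6, 7] ask about fixed $k$ on digraphs of bounded independence number.
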